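\documentclass[reqno]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\bb}{\mathbf b}
\newcommand{\Lf}{\mathbf L}
\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\HH}{\mathcal H}
\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\np}{\nabla_{\!\perp}}
\newcommand{\ga}[1]{\langle #1\rangle}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\ini}{\mathrm{in}}

\begin{document}

\title[Vlasov--Maxwell system to gyrokinetic equations]
{Convergence of the Vlasov--Maxwell system to the nonlinear electromagnetic gyrokinetic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

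\begin{abstract}
The nonlinear gyrokinetic equations are obtained in plasma physics from the Vlasov--Maxwell system by a formal expansion. We prove this reduction in three dimensions for a uniform guide field. The convergence is global in time and holds for weak solutions with bounded density and bounded free energy, with no preparation of the initial data. For well-prepared data it is strong as long as the limit stays regular, and the quasineutral equations are then recovered with an error proportional to the dielectric constant.
\end{abstract}

\maketitle

\section{Introduction and Main Results}\label{S1}

The particles of a hot magnetized plasma rarely collide, and they spiral around the field lines much faster than the turbulence of the plasma evolves. Such a plasma is governed by the Vlasov--Maxwell system
\begin{align}
&\p_\tau F_s+v\cdot\nabla_yF_s+\Omega_s(\mathcal E+v\times\mathcal B)\cdot\nabla_vF_s=0,\label{vm1}\\
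&\lambda\p_\tau\mathcal E-\nabla_y\times\mathcal B+j[F]=0,\qquad \lambda\nabla_y\cdot\mathcal E=\rho[F],\label{vm2}\\
&\p_\tau\mathcal B+\nabla_y\times\mathcal E=0,\qquad \nabla_y\cdot\mathcal B=0.\label{vm3}
\end{align}
The unknowns are the distribution functions $F_s(\tau,y,v)\ge0$, $v\in\R^3$, and the electromagnetic field $(\mathcal E,\mathcal B)$. The index $s$ runs over finitely many species with masses $m_s>0$ and charges $e_s\ne0$, and $\Omega_s=e_s/m_s$. The number $\lambda>0$ is the dielectric constant, and
\[
\rho[F]=\sum_se_s\int F_s\dif v,\qquad j[F]=\sum_se_s\int vF_s\dif v .
\]
From now on we drop the index $s$, and a sum without an index runs over the species.

The guide field $\bb=(0,0,1)$ and the Maxwellians
\[
M=n\Big(\frac m{2\pi T}\Big)^{3/2}\exp\Big(-\frac{m|v|^2}{2T}\Big),\qquad n,T>0,\qquad \sum en=0,
\]
form a steady state. The gyrokinetic ordering concerns fluctuations whose amplitude and frequency are of order $\ep$. Their wavelength is comparable to the Larmor radius across the field and $1/\ep$ times longer along it. Thus we put
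\[
t=\ep\tau,\quad x=(y_1,y_2,\ep y_3)\in\T^3,\quad F=M+\ep f,\quad \mathcal E=\ep E,\quad \mathcal B=\bb+\ep B,
\]
where $\T=\R/2\pi\mathbb Z$. Let $\np=(\p_1,\p_2,0)$, $\nabla_\ep=\np+\ep\bb\p_3$, and
\[
\D=v\cdot\np+\Omega(v\times\bb)\cdot\nabla_v,\qquad N=\frac eTM,\qquad \Lf=E+v\times B .
\]
Then $U=(f,E,B)$ solves
\begin{align}
&\ep(\p_t+v_3\p_3)f+\D f-Nv\cdot E+\ep\Omega\nabla_v\cdot(\Lf f)=0,\label{s1}\\
&\lambda\ep\p_tE-\nabla_\ep\times B+j[f]=0,\qquad\lambda\nabla_\ep\cdot E=\rho[f],\label{s2}\\
&\ep\p_tB+\nabla_\ep\times E=0,\qquad\nabla_\ep\cdot B=0.\label{s3}
\end{align}

The flow of $\D$ rotates $v$ about $\bb$ and fixes the guiding center $X=x+v\times\bb/\Omega$. We write $\ga{\cdot}$ for the average over one period of this flow, and call $h$ \emph{invariant} if $h=\ga h$. A bar denotes the mean over $x_\perp=(x_1,x_2)$. Formally, the limit $\ep\to0$ has the form
\begin{equation}\label{form}
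f=h-N\phi+\frac mTMv\cdot u,\qquad E=-\np\phi+\bb\times u,\qquad B=\np\times A+\beta .
\end{equation}
Here $h$ is invariant, $\bar\phi=0$, $\bar A=0$, $\np\cdot A=0$, and the vectors $u,\beta$ are orthogonal to $\bb$ and depend only on $(t,x_3)$. With
\[
\chi=\phi-v\cdot A,\qquad g=h-N\ga\chi,\qquad \{a,b\}=\p_1a\,\p_2b-\p_2a\,\p_1b,
\]
and with $\kappa=\sum e^2n/T$ and $\varrho_0=\sum mn$, the limit equations are
\begin{align}
&(\p_t+u\cdot\np)g+v_3(\p_3+\beta\cdot\np)h+\{\ga\chi,h\}=Nv_3E_\parallel,\label{g1}\\
&(\kappa-\lambda\Delta_\perp)\phi=\rho[h],\qquad-\Delta_\perp A=j[h],\label{g2}\\
&(\varrho_0+\lambda)\p_tu=\p_3\beta,\qquad\p_t\beta=\p_3u.\label{g3}
\end{align}
The mean parallel electric field $E_\parallel(t,x_3)$ is the multiplier of the constraint $j_3[\bar h]=0$ contained in \eqref{g2}. The plane Alfv\'en waves \eqref{g3} evolve by themselves and are usually set to zero. What remains is the nonlinear electromagnetic gyrokinetic system of Frieman and Chen \cite{FC} in a uniform field. For $\lambda=0$ it is the collisionless form of the quasineutral system of \cite{Ho,Sc}. See \cite{BH} for a survey of its formal derivations.

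The rigorous theory has lagged behind. Limits that retain a finite Larmor radius were obtained by Fr\'enod and Sonnendr\"ucker \cite{FS}, Bostan \cite{Bo2} and Bostan, Finot and Hauray \cite{BFH} in two dimensions, and by Han-Kwan \cite{HK} in three. These are the results closest to ours. They are electrostatic, and they concern a plasma so dilute that the term $Nv\cdot E$ is absent from \eqref{s1}. The fast motion is then a free gyration, and the limit contains neither the polarization of the plasma nor magnetic fluctuations. In \eqref{s1}--\eqref{s3} the fast motion is a full linearized Vlasov--Maxwell system, which carries Bernstein, magnetosonic and light waves. Self-consistent magnetic fields, and the interaction of the strong field limit with quasineutrality, are among the open problems listed by Golse \cite{Go}. We know of no previous derivation of \eqref{g1}--\eqref{g2}, even for smooth solutions and short times.

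Our aim is to derive \eqref{g1}--\eqref{g3} from \eqref{s1}--\eqref{s3} for all times and for general data. Let $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2$, and set
\begin{gather*}
(f,f')_M=\sum\iint\frac TMff'\dif v\dif x,\\
(U,U')_\lambda=(f,f')_M+\lambda(E,E')+(B,B').
\end{gather*}
Let $\X$ be the Hilbert space with norm $\|\cdot\|_1$. A state $U\in\X$ is \emph{$\lambda$-balanced} if it has the form \eqref{form} and satisfies \eqref{g2}. For an arbitrary state we define the mean-zero potentials $\phi[E]=(-\Delta_\perp)^{-1}\np\cdot E$ and $A[B]=(-\Delta_\perp)^{-1}\np\times B$, and
\begin{align*}
&g[U]=\ga{f+Nv\cdot A[B]},&&h[U]=\ga{f+N\phi[E]},\\
&\mathsf P[U]=\sum m\int v_\perp\bar f\dif v+\lambda\bar E\times\bb,
&&\mathsf S[U]=\sum m\int v_\perp v_3\bar f\dif v-\bar B_\perp .
\end{align*}
For a state of the form \eqref{form} these equal $g$, $h$, $(\varrho_0+\lambda)u$ and $-\beta$. With $H(F|G)=F\log(F/G)-F+G$, the free energy is
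\[
\HH^\ep=\frac1{\ep^2}\sum T\iint H(F|M)\dif v\dif x+\frac\lambda2\|E\|^2+\frac12\|B\|^2 .
\]

A distributional solution of \eqref{s1}--\eqref{s3}, weakly continuous in time with values in $L^2$, is called \emph{suitable} if
\begin{gather}
0\le F(t)\le\|F(0)\|_{L^\infty},\qquad\HH^\ep(t)\le\HH^\ep(0)\quad\text{for all }t\ge0,\label{su1}\\
\Big|\int_0^\infty\!\!\int_\T(\mathsf P\p_t\theta+\mathsf S\p_3\theta)\dif x_3\dif t+\int_\T(\mathsf P\theta)|_{t=0}\dif x_3\Big|\le C_\theta\,\ep\,\HH^\ep(0)\label{su2}
\end{gather}
for all $\theta\in C_c^\infty([0,\infty)\times\T)$. Here $C_\theta$ depends only on $\theta$ and the physical constants. Condition \eqref{su2} is the balance of transverse momentum. Classical solutions that decay rapidly in $v$ are suitable, and so are the solutions of DiPerna and Lions \cite{DL}.

\begin{prop}\label{Pa}
Let $\ep,\lambda>0$. Assume that $0\le F(0)\in L^\infty$, that $\HH^\ep(0)<\infty$, and that the data satisfy the two divergence constraints. Then \eqref{s1}--\eqref{s3} has a global suitable solution.
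\end{prop}

We turn to the limit system. A \emph{profile} is a family $\psi=(\psi_s)$ of real trigonometric polynomials in $(X_1,X_2)$, whose coefficients are $C_c^\infty(\R^2)$ functions of $(|v|^2/2,v_3)$, such that
\begin{equation}\label{adm}
\sum\int Nv_3\bar\psi\dif v=0 .
\end{equation}
Let $\mathcal T$ be the span of the products $\theta(t,x_3)\psi$ with $\theta\in C_c^\infty([0,\infty)\times\T)$. Condition \eqref{adm} removes the multiplier $E_\parallel$. We call $U\in L^\infty(\R_+;\X)$ a \emph{weak solution} of \eqref{g1}--\eqref{g3} issued from $U_\ini\in\X$ if the following three conditions hold.
\begin{itemize}
\item[(i)] $U(t)$ is $\lambda$-balanced for almost every $t$.
\item[(ii)] \eqref{g3} holds with $(\varrho_0+\lambda)u(0)=\mathsf P[U_\ini]$ and $\beta(0)=\bar B_\ini$.
\item[(iii)] For every $\varphi\in\mathcal T$,
\begin{multline}\label{weak}
\int_0^\infty\sum\iint\Big[g(\p_t+u\cdot\np)\varphi+v_3h(\p_3+\beta\cdot\np)\varphi+h\{\ga\chi,\varphi\}\Big]\dif t\\
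+\sum\iint g[U_\ini]\varphi(0)=0 .
\end{multline}
\end{itemize}
A solution on $[0,t_0]$ is \emph{regular} if $u=\beta=0$, if $\phi$, $A$ and $E_\parallel$ are smooth, and if $|\p_{t,x}^\alpha h|\le C_\alpha\exp(C_\alpha|v|)M$ for all $\alpha$. This notion makes sense for $\lambda=0$ as well.

\begin{prop}\label{Pb}
Let $g_\ini$ be invariant, with $\rho[\bar g_\ini]=j_3[\bar g_\ini]=0$ and $|\p_x^\alpha g_\ini|\le C_\alpha\exp(C_\alpha|v|)M$ for all $\alpha$. Then there is $t_*>0$ such that, for every $\lambda\in[0,1]$, the system \eqref{g1}--\eqref{g3} has a regular solution on $[0,t_*]$ with $g(0)=g_\ini$.
\end{prop}

Our two main results follow.

\begin{thm}\label{th1}
Fix $\lambda>0$. Let $U^\ep$ be suitable solutions of \eqref{s1}--\eqref{s3} such that
\begin{equation}\label{hyp}
\HH^\ep(0)+\|F^\ep(0)\|_{L^\infty}\le C_0,\qquad\int B_3^\ep(0)\dif x=0,\qquad U^\ep(0)\rightharpoonup U_\ini\ \text{in }L^2 .
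\end{equation}
Then $U^\ep$ is bounded in $L^\infty(\R_+;L^2)$, and each of its weak-$*$ limit points $U$ as $\ep\to0$ is a global weak solution of \eqref{g1}--\eqref{g3} issued from $U_\ini$. Moreover,
\begin{equation}\label{fei}
\tfrac12\|U(t)\|_\lambda^2\le\limsup_{\ep\to0}\HH^\ep(0)\qquad\text{for almost every }t .
\end{equation}
\end{thm}

\begin{thm}\label{th2}
Let $U^0$ be a regular solution of \eqref{g1}--\eqref{g3} on $[0,t_0]$ with dielectric constant $\lambda_0\in[0,1]$. There is a constant $L$ with the following property. Let $\lambda\in(0,1]$, let $U^\ep$ be as in Theorem \ref{th1}, and assume that $\HH^\ep(0)\to\frac12\|U_\ini\|_\lambda^2$. Then
\begin{multline}\label{rate}
\limsup_{\ep\to0}\sup_{0\le t\le t_0}\Big\{\|(1+|v|^2)(f^\ep-f^0)\|_{L^1}+\sqrt\lambda\,\|E^\ep-E^0\|+\|B^\ep-B^0\|\Big\}\\
\le L\big(\|U_\ini-U^0(0)\|_\lambda+|\lambda-\lambda_0|\big).
\end{multline}
\end{thm}

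\begin{rem}
The second condition in \eqref{hyp} normalizes the guide field, and the third always holds along a subsequence. The constant $C_0$ is arbitrary, and the data may contain fast waves as large as the slow motion. For such data the convergence cannot be strong, as spatially homogeneous plasma oscillations show.
\end{rem}

\begin{rem}
If $\lambda=\lambda_0$ and $U_\ini=U^0(0)$, then \eqref{rate} gives strong convergence of the whole family. For any $\lambda$ there are data for which the right-hand side is $O(|\lambda-\lambda_0|)$. Take $E^\ep(0)=E^0(0)$, $B^\ep(0)=\nabla_\ep\times A^0(0)$ and
\[
f^\ep(0)=f^0(0)\mathbf 1_{\{|v|^2\le|\log\ep|\}}+c_\ep(x)N,
\]
with $c_\ep$ fixed by Gauss's law. The choice $\lambda_0=0$ then yields the quasineutral system with an error $O(\lambda)$.
\end{rem}

\begin{rem}
We do not treat curved guide fields or backgrounds that vary on the transverse scale $1/\ep$. The limit $\lambda\to0$ is taken after $\ep\to0$, and we obtain no rate in $\ep$. Uniqueness of weak solutions is not claimed.
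\end{rem}

Let us describe the proofs. We start from the idea by which Jiang and Li \cite{JL} justified the magnetohydrodynamic approximation. They measure the error in an energy that weights the electric field by the dielectric constant, so that the singular Maxwell terms cancel. A constitutive law, Ohm's law, then controls the electric error without that weight. It absorbs both the Lorentz force and the displacement current of the limit solution. Here the weighted energy is $\|\cdot\|_\lambda$. There is no resistivity, and the part of Ohm's law is played by the polarization relation
\[
f-\ga f=-N(\phi-\ga\phi)+\frac mTMv\cdot u .
\]
It bounds $\phi$ uniformly in $\lambda$. The remaining derivative in the electric drift is supplied by two gyroaverages, each of which gains half a derivative. This smoothing was exploited by Hauray and Nouri \cite{HN} for a diffusive gyrokinetic model.

To use this scheme for weak solutions, we must show that the fast waves exert no mean force on the slow motion. The new ingredient is Lemma \ref{Lc}. Tested against an invariant function, the Lorentz term vanishes on every plane wave whose frequency in $(t,x_3)$ is not zero. It also vanishes on the limits of such waves as that frequency tends to zero, because Landau resonance leaves only plane Alfv\'en waves. We turn these identities into an inequality as in Tartar's proof of compensated compactness \cite{Ta}. Cancellations of a similar kind are known for acoustic waves \cite{LM} and for geophysical flows \cite{EM}. Our handling of the entropy follows Bardos, Golse and Levermore \cite{BGL}.

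Strongly magnetized plasmas have also been studied in other regimes. For guiding-center limits, in which the Larmor radius vanishes, see \cite{GS,Br} for the Vlasov--Poisson system and \cite{Bo1} for a two-dimensional Vlasov--Maxwell system. Uniform lifespans in a strong external field are obtained in \cite{CI}, and the linearized electrostatic problem in a uniform field is analyzed in \cite{BW}. At the fluid level, the Hasegawa--Mima equation has recently been derived in \cite{BFT}.

\medskip
We close the introduction with some conventions and known facts.

(1) The sign $\iint$ denotes integration in space and velocity. Constants $C$ and $c$ are independent of $\ep$. The gyroaverage is the orthogonal projection onto $\ker\D$. It commutes with $\p_t$, with $\nabla_x$, and with multiplication by functions of $(|v_\perp|,v_3)$. For $k\in\mathbb Z^2$,
\begin{equation}\label{bes}
\ga{\mathrm e^{ik\cdot x_\perp}}=J_0(|k||v_\perp|/\Omega)\,\mathrm e^{ik\cdot X_\perp},\qquad|J_0(z)|\le\min(1,C|z|^{-1/2}).
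\end{equation}

(2) Let $\mathsf B\subset\R^3$ be a ball and $\theta\in C_c^\infty(\mathsf B)$. If $i(\sigma+v\cdot\mathbf k)f=G$ with $(\sigma,\mathbf k)\in\R\times\R^3$, then the averaging lemma of \cite{DL} reads
\begin{equation}\label{avg}
\Big|\int f\theta\dif v\Big|\le C_\theta R^{-1/4}\big(\|f\|_{L^2(\mathsf B)}+\|G\|_{H^{-1}(\mathsf B)}\big),\qquad R=1+|\sigma|+|\mathbf k| .
\end{equation}
It follows by cutting the integral smoothly at $|\sigma+v\cdot\mathbf k|=R^{1/2}$.

(3) On $\T^3$, for $1\le|\alpha|\le r$, one has (see \cite{KM})
\begin{equation}\label{mos}
\|\p^\alpha(ab)-a\p^\alpha b\|\le C_r\big(\|\nabla a\|_{L^\infty}\|b\|_{H^{r-1}}+\|a\|_{H^r}\|b\|_{L^\infty}\big).
\end{equation}

(4) We have $H(F|G)\ge(\sqrt F-\sqrt G)^2$ and $aF\le H(F|M)+M\exp a$. The choice $a=m|v|^2/4T$ gives
\begin{equation}\label{tail}
\iint_{|v|>R}|v|^2(F+M)\le C\ep^2\HH^\ep+C\exp(-cR^2).
\end{equation}

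Section \ref{S2} derives an averaged form of the Vlasov equation, studies balanced states, and proves the two existence results. Theorems \ref{th1} and \ref{th2} are proved in Sections \ref{S3} and \ref{S4}.

\section{Derivation of the averaged system and existence of solutions}\label{S2}

We first eliminate the singular electric term from \eqref{s1}. Every field $E$ satisfies
\begin{equation}\label{hel}
E=\bar E-\np\phi[E]+A[\np\times E],\qquad A[\bb\times E]=\phi[E]\,\bb .
\end{equation}
Put $u=\bar E\times\bb$ and $\Phi=\phi[E]-v\cdot u/\Omega$. Then
\begin{equation}\label{Phi}
v\cdot(\bar E-\np\phi[E])=v_3\bar E_3-\D\Phi .
\end{equation}
Faraday's law reads $\np\times E=-\ep(\p_tB+\bb\times\p_3E)$. Hence
\begin{equation}\label{vE}
\ga{v\cdot E}=v_3\bar E_3-\ep\p_t\ga{v\cdot A[B]}-\ep v_3\p_3\ga{\phi[E]} .
\end{equation}
Test \eqref{s1} with $\varphi/\ep$, where $\varphi\in\mathcal T$. Since $\D\varphi=0$, the relations \eqref{vE} and \eqref{adm} give the exact identity
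\begin{multline}\label{exact}
\int_0^\infty\Big\{\sum\iint\big(g[U]\p_t\varphi+v_3h[U]\p_3\varphi\big)+\Q_\varphi(U)\Big\}\dif t\\
+\sum\iint g[U(0)]\varphi(0)=0,
\end{multline}
where
\[
\Q_\varphi(U)=\sum\Omega\iint f\,\Lf\cdot\nabla_v\varphi .
\]
Let $\varphi_{(1)}$ and $\varphi_{(2)}$ be the derivatives of $\varphi$ with respect to the arguments $|v|^2/2$ and $v_3$, at fixed $X$. They are invariant, and
\begin{equation}\label{dv}
\nabla_v\varphi=\Omega^{-1}\bb\times\np\varphi+\varphi_{(1)}v+\varphi_{(2)}\bb .
\end{equation}

\begin{lem}\label{La}
A state $U\in\X$ with $\bar B_3=0$ is $\lambda$-balanced if and only if
\begin{equation}\label{stat}
\begin{gathered}
\D f=Nv\cdot E,\qquad\np\times E=0,\qquad\np\cdot B=0,\\
\np\times B=j[f],\qquad\lambda\np\cdot E=\rho[f].
\end{gathered}
\end{equation}
In that case, for $\varphi\in\mathcal T$,
\begin{equation}\label{Qbal}
\Q_\varphi(U)=\sum\iint\big[h\{\ga\chi,\varphi\}+g\,u\cdot\np\varphi+v_3h\,\beta\cdot\np\varphi\big].
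\end{equation}
\end{lem}

\begin{proof}
Assume \eqref{stat}. By \eqref{hel} and \eqref{Phi}, $\D(f+N\Phi)=Nv_3\bar E_3$. Taking the gyroaverage gives $\bar E_3=0$, so $h=f+N\Phi$ is invariant. This is \eqref{form} with $A=A[B]$ and $\beta=\bar B$. Since $\sum en=0$, we have $\rho[f]=\rho[h]-\kappa\phi$ and $j[f]=j[h]$, which gives \eqref{g2}. The converse is the same computation.

To prove \eqref{Qbal}, note that $\Lf=-\np\chi-\D A+\bb\times u+v\times\beta$. Therefore
\[
\ga\Lf=-\np\ga\chi+\bb\times(u+v_3\beta),\qquad\ga{v\cdot\Lf}=0,\qquad\ga{\bb\cdot\Lf}=0 .
\]
By \eqref{dv}, the part $h$ of $f$ contributes
\[
\sum\iint h\big(\{\ga\chi,\varphi\}+(u+v_3\beta)\cdot\np\varphi\big).
\]
For the part $-N\Phi$ we integrate by parts in $v$ and use $v\cdot\Lf=-\D\Phi$. It contributes
\[
\sum\iint\varphi N\Big(\frac e{2T}\D(\Phi^2)-u\cdot\Lf\Big)
=\sum\iint\varphi N\big(u\cdot\np\ga\chi-v_3\,u\cdot(\bb\times\beta)\big).
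\]
The last term vanishes by \eqref{adm}. An integration by parts in $x_\perp$ gives \eqref{Qbal}.
\end{proof}

The next lemma contains the estimates that replace Ohm's law. Set $w=1+|v|$ and $\varsigma=w+|v_\perp|^{-1/2}$, and note that $\varsigma^2$ is locally integrable. The seminorm $\|U\|_0$ does not involve $E$.

\begin{lem}\label{Lb}
Let $\lambda\ge0$. The constants below do not depend on $\lambda$.

{\rm(i)} If $U\in\X$ and $U'$ is balanced for some dielectric constant, then
\begin{equation}\label{dual}
(g[U],h')_M=(U,U')_\lambda-(\mathsf P[U],u')-(\bar B,\beta')+(\rho[f]-\lambda\np\cdot E,\phi').
\end{equation}

{\rm(ii)} If $U$ has the form \eqref{form}, then
\begin{equation}\label{pol}
\|\phi\|+\|u\|+\|\beta\|+\|\np A\|+\|h\|_M+\|g\|_M\le C\|U\|_0 .
\end{equation}

{\rm(iii)} If in addition $(\kappa-\lambda\Delta_\perp)\phi=\rho[h]+d$, then for almost every $v$,
\begin{equation}\label{gain}
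\|\ga\chi(\cdot,v)\|\le Cw\|U\|_0,\qquad\|\np\ga\chi(\cdot,v)\|\le C\varsigma\big(\|U\|_0+\|d\|_{H^1}\big).
\end{equation}
\end{lem}

\begin{proof}
(i) Since $h'$ is invariant, $(g[U],h')_M=(f,h')_M+(A[B],j[h'])$. The second term equals $(B,B'-\beta')$ by \eqref{g2}. By \eqref{form}, the first equals
\[
(f,f')_M+(\rho[f],\phi')-\sum m\iint f\,v\cdot u' .
\]
It remains to use $(\np\cdot E,\phi')=(E,E')-(\bar E\times\bb,u')$.

(ii) The two terms of $f-\ga f=-N(\phi-\ga\phi)+\frac mTMv\cdot u$ are orthogonal, because the first has mean zero in $x_\perp$. On the mode $k\ne0$, the squared norm of the first is $|\phi_k|^2\sum(e^2/T)\int M(1-J_0^2)\dif v$. The factor of $|\phi_k|^2$ is positive and tends to $\kappa$ as $|k|\to\infty$. Hence $\|\phi\|+\|u\|\le C\|f\|_M$. The other bounds follow from \eqref{form}.

(iii) The first bound follows from (ii), and so does the bound on $\np\ga{v\cdot A}$. Since $h$ is invariant, \eqref{bes} gives
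\[
|\rho[h]_k|\le\sum|e|\int|J_0||h_k|\dif v\le C|k|^{-1/2}\|M^{-1/2}h_k\|_{L^2_v}.
\]
Thus $\||\np|^{1/2}\phi\|\le C(\|h\|_M+\|d\|_{H^1})$. A second use of \eqref{bes} bounds $\|\np\ga\phi(\cdot,v)\|$ by $C|v_\perp|^{-1/2}\||\np|^{1/2}\phi\|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pa}]
Fix $\ep$ and an even mollifier $\eta_\delta$ in $x$. Replace $(E,B)$ by $\eta_\delta*(E,B)$ in \eqref{s1} and in the data, and replace $(\rho,j)$ by $\eta_\delta*(\rho,j)$ in \eqref{s2}. This is the standard regularization; see \cite{DL,Re}. It has a global solution in which $F$ is carried by a measure-preserving flow and the energy and the mean of $B$ are conserved. Hence $\HH^\ep$ is conserved. As in \cite{DL}, the velocity averages are compact by \eqref{avg}, and a subsequence converges weakly at each time to a solution as $\delta\to0$. Lower semicontinuity gives \eqref{su1}.

We check \eqref{su2}. Since $\sum en=0$, the regularized solution satisfies
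\[
\sum m\int v_\perp(\p_t+v_3\p_3)\bar f\dif v
=\ep^{-1}\bar j\times\bb+\overline{(\rho\,\eta_\delta*E+j\times\eta_\delta*B)}_\perp .
\]
The bounds on $F$ and on the kinetic energy imply that $\rho$ and $j$ are bounded in $L^{5/4}$, uniformly in $\delta$. After testing with $\theta$, we may therefore put the mollifier on $\rho$ and $j$ in each term on the right. By Young's inequality the error is $O(\delta\|\eta_\delta\|_{L^{10/7}})=O(\delta^{1/10})$. Maxwell's equations then turn the right-hand side into
\[
-\lambda\p_t\bar E\times\bb+\p_3\bar B_\perp+\ep\p_3\overline{(\lambda E_3E+B_3B)}_\perp-\ep\lambda\p_t\overline{(E\times B)}_\perp .
\]
The quadratic terms contribute at most $C_\theta\ep\HH^\ep(0)$. As $\delta\to0$, the term containing $\mathsf P$ converges. The term containing $\mathsf S$ converges up to an error $C_\theta\ep\HH^\ep(0)$, by \eqref{tail}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pb}]
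Let $g$ be invariant with $\rho[\bar g]=j_3[\bar g]=0$, and take $u=\beta=0$. For each $k\ne0$, the equations \eqref{g2} with $h=g+N\ga\chi$ form a square linear system for $(\phi_k,A_k)$. Any solution has $\np\cdot A=0$, since $\np\cdot j[h]=\rho[\D h]=0$. By \eqref{dual}, $\|U\|_\lambda^2=(g,h)_M$. Together with \eqref{pol}, this shows that the system is uniquely solvable and that $\|U\|_\lambda$ is equivalent to $\|g\|_M$, uniformly in $\lambda$.

With $\mathbf V=\bb\times\np\ga\chi$, equation \eqref{g1} becomes
\begin{equation}\label{geq}
\p_tg+v_3\p_3g+\mathbf V\cdot\np g=Nv_3\big(E_\parallel-\p_3\ga\chi\big),\qquad E_\parallel=\frac{\p_3j_3[v_3\bar g]}{j_3[Nv_3]} .
\end{equation}
This equation preserves invariance and the two constraints on $\bar g$. For $r\ge4$ put
\[
Z_r^2=\sum_{|\alpha|\le r}\|\p_x^\alpha U\|_\lambda^2,\quad
y_r=\|g(t,\cdot,v)\|_{H^{r-1}},\quad z_r=\|\np g(t,\cdot,v)\|_{H^{r-1}} .
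\]
By \eqref{gain}, $\|\mathbf V\|_{H^{r-1}}\le CwZ_r$ and $\|\mathbf V\|_{H^r}\le C\varsigma Z_r$. Energy estimates for \eqref{geq} at fixed $v$, using \eqref{mos}, give
\begin{equation}\label{yz}
\begin{aligned}
\p_ty_r&\le CwZ_4y_r+CwZ_r(y_4+wM),\\
\p_tz_r&\le CwZ_4z_r+C\varsigma Z_r(y_4+wM).
\end{aligned}
\end{equation}

Next, $\frac12\frac{\rm d}{{\rm d}t}\|\p^\alpha U\|_\lambda^2=(\p_t\p^\alpha g,\p^\alpha h)_M$ by \eqref{dual}. The terms $v_3\p_3h$ and $Nv_3E_\parallel$ contribute nothing. The leading transport term is
\[
(\mathbf V\cdot\np\p^\alpha g,\p^\alpha h)_M=-(\p^\alpha g,N\mathbf V\cdot\np\p^\alpha\ga\chi)_M=O(Z_4Z_r^2).
\]
Estimating the commutator by \eqref{mos}, we find
\begin{equation}\label{Z}
Z_r'\le CZ_4Z_r+C\big\|M^{-1/2}(wZ_4z_r+\varsigma Z_ry_4)\big\|_{L^2_v}.
\end{equation}

Let $K=1+\sup_\lambda Z_4(0)$. As long as $t\le1$ and $Z_4\le K$, the inequalities \eqref{yz} give $y_4\le C\exp(Cw)M$ and then
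\[
y_r+\varsigma^{-1}z_r\le C\exp(Cw)M\Big(1+\sup_{[0,t]}Z_r\Big).
\]
Hence $Z_r'\le C_{K,r}(1+\sup_{[0,t]}Z_r)$ by \eqref{Z}. The case $r=4$ gives a time $t_*>0$, independent of $\lambda$, up to which $Z_4\le K$. All the $Z_r$ are then bounded on $[0,t_*]$, and $y_r\le C_r\exp(C_rw)M$.

To construct the solution, project the data and the term $\mathbf V\cdot\np g$ onto frequencies at most $R$ in $x$, and multiply that term by $\mathbf 1_{\{|v|\le R\}}$. The resulting equation is a locally Lipschitz perturbation of free transport. It obeys the estimates above uniformly in $R$. As $R\to\infty$, along a subsequence, the potentials converge strongly and $g$ converges weakly to a solution. The bounds on time derivatives follow from \eqref{geq}.
\end{proof}

\section{Uniform estimates and proof of Theorem \ref{th1}}\label{S3}

In this section $\lambda>0$ is fixed, constants may depend on it, and \eqref{hyp} holds. We set
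\[
q^\ep=\frac{\sqrt{F^\ep}-\sqrt M}\ep,\qquad W^\ep=(2\sqrt Mq^\ep,E^\ep,B^\ep),
\]
so that $f^\ep=2\sqrt Mq^\ep+\ep(q^\ep)^2$.

\begin{lem}\label{Lu}
Uniformly in $t\ge0$ and $\ep\le1/2$,
\begin{equation}\label{unif}
\|W^\ep\|_\lambda+\|f^\ep\|+\|\ep f^\ep\|_{L^\infty}\le C,\qquad\iint w^2(q^\ep)^2\le C|\log\ep| .
\end{equation}
Moreover, as $\ep\to0$,
\begin{equation}\label{mod}
\tfrac14\|W^\ep(t)-V\|_\lambda^2\le\HH^\ep(0)-(W^\ep(t),V)_\lambda+\tfrac12\|V\|_\lambda^2+o(1),
\end{equation}
uniformly for $t\ge0$ and for $V$ in a compact subset of $\X$.
\end{lem}

\begin{proof}
By \eqref{su1}, $q^\ep$ is bounded in $L^2$ and $|f^\ep|=|q^\ep|(\sqrt{F^\ep}+\sqrt M)\le C|q^\ep|$. The last bound in \eqref{unif} follows from \eqref{tail} with $R^2=C|\log\ep|$.

For a bounded function $a(x,v)$, Taylor's formula gives
\[
\ep^{-2}H\big(F^\ep|M\exp(\ep a)\big)=\ep^{-2}H(F^\ep|M)-f^\ep a+\tfrac12Ma^2+O(\ep M).
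\]
The left-hand side is at least $(q^\ep-\frac12\sqrt Ma+O(\ep\sqrt M))^2$. This proves \eqref{mod} when the first component of $V$ is $Ma$. Such states are dense in $\X$, and $W^\ep$ is bounded.
\end{proof}

Passing to a subsequence, we may assume that $U^\ep$ and $W^\ep$ converge weakly-$*$. By \eqref{unif} they have the same limit $U\in L^\infty(\R_+;\X)$, and likewise $U_\ini\in\X$. The theorem rests on the following weak continuity property.

\begin{prop}\label{Pc}
For every $\varphi\in\mathcal T$,
\[
\lim_{\ep\to0}\int_0^\infty\Q_\varphi(U^\ep)\dif t=\int_0^\infty\Q_\varphi(U)\dif t .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{th1}]
By \eqref{unif}, the moments $\rho$, $j$, $\mathsf P$ and $\mathsf S$ converge in distributions. Letting $\ep\to0$ in \eqref{s1}--\eqref{s3} gives \eqref{stat}. The mean of \eqref{s3} is
\[
\p_t\bar B^\ep+\bb\times\p_3\bar E^\ep=0,\qquad\p_3\bar B_3^\ep=0 .
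\]
Hence $\bar B^\ep_3=0$ by \eqref{hyp}, and $U$ is balanced by Lemma \ref{La}. The same equation and \eqref{su2} yield \eqref{g3} with its initial data. We obtain \eqref{weak} from \eqref{exact}, Proposition \ref{Pc} and \eqref{Qbal}.

Finally, \eqref{mod} gives $(U(t),V)_\lambda-\frac12\|V\|_\lambda^2\le\limsup\HH^\ep(0)$ for almost every $t$ and all $V$ in a countable dense set. Letting $V\to U(t)$ proves \eqref{fei}.
\end{proof}

To prove Proposition \ref{Pc}, we first study a single frequency in $(t,x_3)$. Fix a profile $\psi$. For a complex state $V=(f,E,B)$ that does not depend on $(t,x_3)$, let
\[
\mathsf Q(V)=\operatorname{Re}\sum\Omega\int_{\T^2}\int f^*\,\Lf\cdot\nabla_v\psi\dif v\dif x_\perp ,
\]
where the star denotes conjugation. Let $P_\Lambda$ be the projection onto transverse frequencies $|k|\le\Lambda$, and let $\X_\Lambda$ be the space of such states with $V=P_\Lambda V$ and $\|V\|_\lambda<\infty$. The fields of these states lie in a finite-dimensional space. Therefore $\mathsf Q$ is weakly sequentially continuous on $\X_\Lambda$.

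For $\zeta=(\zeta_0,\zeta_3)\in\R^2\setminus\{0\}$, put
\[
\nabla_\zeta=\np+i\zeta_3\bb,\qquad D_\zeta=i(\zeta_0+\zeta_3v_3)+\D .
\]
With $\|G\|_*=\|(1+|v|^2)^{-1}G\|_{L^2(\T^2;H^{-3}(\R^3))}$, define the residual
\begin{align*}
\mathsf R(\zeta,V)={}&\frac1{|\zeta|}\Big(\|D_\zeta f-Nv\cdot E\|_*+\|i\zeta_0B+\nabla_\zeta\times E\|+\|\nabla_\zeta\cdot B\|\Big)\\
&+\|i\lambda\zeta_0E-\nabla_\zeta\times B+j[f]\|+\|\lambda\nabla_\zeta\cdot E-\rho[f]\| .
\end{align*}

\begin{lem}\label{Lc}
For all $\Lambda,\delta>0$ there is $C_{\Lambda,\delta}$ such that
\[
|\mathsf Q(V)|\le\delta\|V\|_\lambda^2+C_{\Lambda,\delta}\,\mathsf R(\zeta,V)^2
\]
whenever $V\in\X_\Lambda$ and $0<|\zeta|\le\Lambda$.
\end{lem}

\begin{proof}
If the claim fails, there are $V^n$ and $\zeta^n$ with $\|V^n\|_\lambda=1$, $|\mathsf Q(V^n)|\ge\delta$ and $\mathsf R(\zeta^n,V^n)\to0$. We may assume that $V^n\rightharpoonup V$ and $\zeta^n\to\zeta$. Then $|\mathsf Q(V)|\ge\delta$, and the five expressions inside the norms in $\mathsf R$ vanish at $(\zeta,V)$. We show that $\mathsf Q(V)=0$.

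\emph{Case 1: $\zeta_0\ne0$.} Let $\mathbf A=iE/\zeta_0$ and $a=v\cdot\mathbf A$. Then $B=\nabla_\zeta\times\mathbf A$, so
\[
\Lf=\nabla_\zeta a-D_\zeta\mathbf A,\qquad D_\zeta f=-i\zeta_0Na .
\]
Since $\mathbf A=\nabla_va$, it follows that
\begin{equation}\label{split}
\Lf\cdot\nabla_v\psi=\mathcal Ya-D_\zeta(\mathbf A\cdot\nabla_v\psi),\qquad
\mathcal Y=\nabla_v\psi\cdot\nabla_\zeta+(\D\nabla_v\psi)\cdot\nabla_v .
\end{equation}
For the second term of \eqref{split}, integration by parts and $Nv=-\Omega\nabla_vM$ give
\begin{align*}
-\iint f^*D_\zeta(\mathbf A\cdot\nabla_v\psi)&=i\zeta_0\iint N(v\cdot\mathbf A^*)(\mathbf A\cdot\nabla_v\psi)\\
&=i\zeta_0\Omega\iint\psi\,\mathbf A^*\cdot(\nabla_v^2M)\mathbf A .
\end{align*}
This number is purely imaginary.

For the first term, \eqref{dv} gives
\[
\mathcal Y=\Omega^{-1}\{\psi,\cdot\}+\psi_{(1)}(\D+i\zeta_3v_3)+i\zeta_3\psi_{(2)} .
\]
Its coefficients are real and invariant, so $\mathcal Y$ commutes with the flow of $\D$. Expand $f=\sum_lf_l$ and $a=\sum_la_l$ in the mutually orthogonal eigenspaces $\D=il\Omega$, $l\in\mathbb Z$. On the $l$-th eigenspace $D_\zeta=i\sigma_l$, where $\sigma_l=\zeta_0+\zeta_3v_3+l\Omega$ is real. Thus $\sigma_lf_l=-\zeta_0Na_l$ and
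\[
\iint f^*\mathcal Ya=-\frac1{\zeta_0}\sum_l\int\frac{\sigma_l}N\Big(\int_{\T^2}f_l^*\,\mathcal Yf_l\dif x_\perp\Big)\dif v .
\]
On this eigenspace $\mathcal Y$ is a real divergence-free vector field in $x_\perp$ plus multiplication by an imaginary function. Since $f_l$ is a trigonometric polynomial in $x_\perp$, each inner integral is purely imaginary. Hence $\mathsf Q(V)=0$.

\emph{Case 2: $\zeta_0=0$ and $\zeta_3\ne0$.} Now $E=-\nabla_\zeta p$ for a scalar $p(x_\perp)$, and $D_\zeta(f+Np)=0$. Each $\sigma_l$ is nonzero for almost every $v$, so $f=-Np$. Gauss's law becomes $(\kappa+\lambda\zeta_3^2-\lambda\Delta_\perp)p=0$. Hence $f=0$ and $\mathsf Q(V)=0$.

\emph{Case 3: $\zeta=0$.} We may assume that $\zeta^n/|\zeta^n|\to(\nu_0,\nu_3)$. The means of the second and third expressions in $\mathsf R$ show that $|\bar B^n_3|\le C\mathsf R(\zeta^n,V^n)$. By Lemma \ref{La}, $V$ is balanced. The computation that led to \eqref{vE} gives, in distributions,
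\[
i\zeta_0^n\,g[V^n]+i\zeta_3^nv_3\,h[V^n]-Nv_3\bar E^n_3=o(|\zeta^n|).
\]
Dividing by $|\zeta^n|$ and passing to the limit, we obtain a constant $\gamma$, common to all species, such that
\begin{equation}\label{res}
\nu_0g+\nu_3v_3h=\gamma Nv_3 .
\end{equation}

The mean of \eqref{res} is $(\nu_0+\nu_3v_3)\bar h=\gamma Nv_3$. If $\nu_0\nu_3\ne0$, then $\gamma=0$ because $\bar h$ is square integrable near $v_3=-\nu_0/\nu_3$. If $\nu_0=0$, then $\gamma=0$ because $\rho[\bar h]=0$. If $\nu_3=0$, then $\gamma=0$ because $j_3[\bar h]=0$. In all cases $\bar h=0$, and \eqref{res} becomes
\[
(\nu_0+\nu_3v_3)h=\nu_0N\ga\chi .
\]

We claim that $(g^*,h)_M=0$. If $\nu_0\nu_3=0$, then $g=0$ or $h=0$. Otherwise, note that $\ga\chi$ is affine in $v_3$ with slope $-\ga{A_3}$. Square integrability of $h$ forces it to vanish at $v_3=-\nu_0/\nu_3$. Therefore
\[
h=-\frac{\nu_0}{\nu_3}N\ga{A_3},\qquad g=Nv_3\ga{A_3}.
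\]
One is even in $v_3$ and the other is odd, which proves the claim.

The state $V-\bar V$ is balanced, with the same $g$ and $h$ as $V$ and with $u=\beta=0$. Applying \eqref{dual} to its real and imaginary parts gives $\|V-\bar V\|_\lambda=0$. Hence $g=h=0$. Finally, \eqref{Qbal} applied to $\operatorname{Re}V$ and $\operatorname{Im}V$ gives $\mathsf Q(V)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pc}]
By \eqref{unif}, $\Q_\varphi(U^\ep)$ is bounded uniformly in $t$, so we may suppose that $\varphi$ vanishes near $t=0$. Every test function is a difference of squares of test functions. It therefore suffices to treat $\varphi=\vartheta^2\psi$, with $\vartheta\in C_c^\infty((0,\infty)\times\T)$ real.

Let a hat denote the unitary Fourier transform in $(t,x_3)$, with dual variable $\xi\in\R\times\mathbb Z$, and put $\zeta=\ep\xi$. By Plancherel's theorem,
\[
I^\ep:=\int_0^\infty\Q_\varphi(U^\ep)\dif t=\int\mathsf Q(\widehat{\vartheta U^\ep})\dif\xi .
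\]

\emph{Step 1: the highest frequencies.} Since $\ep f^\ep$ is bounded in $L^\infty$, equation \eqref{s1} shows that $(\ep\p_t+v\cdot\nabla_\ep)(\vartheta f^\ep)$ is bounded in $L^2_{t,x}(H^{-1}(\mathsf B))$ for each ball $\mathsf B$. Apply \eqref{avg} with $\sigma=\zeta_0$ and $\mathbf k=(k,\zeta_3)$. As $\psi$ has finitely many transverse modes, we get for large $\Lambda$, uniformly in $\ep$,
\begin{equation}\label{st1}
I^\ep=\int_{|\xi|\le\Lambda/\ep}\mathsf Q(P_\Lambda\widehat{\vartheta U^\ep})\dif\xi+O(\Lambda^{-1/4}).
\end{equation}

\emph{Step 2: the intermediate frequencies.} Let $G$ be bounded in $L^2_tL^1_x$, with values in a Hilbert space. Each Fourier coefficient of $G$ in $x$ is then bounded in $L^2_t$. Summing over $\xi_3$, we find for $K\ge1$ that
\begin{equation}\label{L1}
\int_{|\xi|\ge K}\frac{\|P_\Lambda\hat G\|^2}{|\xi|^2}\dif\xi\le\frac{C_\Lambda}K,\qquad
\int_{|\xi|\le\Lambda/\ep}\|P_\Lambda\hat G\|^2\dif\xi\le\frac{C_\Lambda}\ep .
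\end{equation}
Put $V^\ep(\xi)=P_\Lambda\widehat{\vartheta W^\ep}(\xi)$. The second bound, applied to the moments of $\vartheta(q^\ep)^2$, lets us replace $P_\Lambda\widehat{\vartheta U^\ep}$ by $V^\ep$ in \eqref{st1}. The error is at most $C_\Lambda\sqrt\ep$.

We now estimate $\mathsf R(\zeta,V^\ep)$. By \eqref{s1}, the first expression in $\mathsf R$ equals
\begin{gather*}
\ep P_\Lambda\big(\hat G_1-D_\zeta\hat G_2\big),\\
G_1=f^\ep(\p_t+v_3\p_3)\vartheta-\vartheta\Omega\nabla_v\cdot(\Lf^\ep f^\ep),\qquad G_2=\vartheta(q^\ep)^2 .
\end{gather*}
By \eqref{unif} and the embedding $L^1(\R^3)\subset H^{-2}(\R^3)$, the function $(1+|v|^2)^{-1}G_1$ is bounded in $L^2_tL^1_xH^{-3}_v$ and $G_2$ is bounded in $L^2_tL^1_xH^{-2}_v$. For $|\zeta|\le\Lambda$, the operator $D_\zeta P_\Lambda$ is uniformly bounded from $L^2(\T^2;H_v^{-2})$ to the norm $\|\cdot\|_*$.

The other four expressions contain the terms in which a derivative falls on $\vartheta$. These are $\ep$ times transforms of functions bounded in $L^2_{t,x}$. The last two also contain $\ep\vartheta j[(q^\ep)^2]$ and $\ep\vartheta\rho[(q^\ep)^2]$, which are $O(\ep|\log\ep|)$ in $L^2_tL^1_x$. Since $\ep/|\zeta|=1/|\xi|$, the bounds \eqref{L1} give
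\[
\int_{K\le|\xi|\le\Lambda/\ep}\mathsf R(\ep\xi,V^\ep)^2\dif\xi\le C_\Lambda\big(K^{-1}+\ep|\log\ep|^2\big).
\]
Lemma \ref{Lc} now yields, for every $\delta>0$,
\begin{equation}\label{st2}
\limsup_{\ep\to0}\int_{K\le|\xi|\le\Lambda/\ep}|\mathsf Q(V^\ep)|\dif\xi\le C\delta+\frac{C_{\Lambda,\delta}}K .
\end{equation}

\emph{Step 3: the bounded frequencies.} The states $V^\ep(\xi)$ are bounded in $\X_\Lambda$ uniformly in $\xi$, and for each $\xi$ they converge weakly to $P_\Lambda\widehat{\vartheta U}(\xi)$. Weak continuity of $\mathsf Q$ and dominated convergence give
\[
\int_{|\xi|<K}\mathsf Q(V^\ep)\dif\xi\longrightarrow\int_{|\xi|<K}\mathsf Q(P_\Lambda\widehat{\vartheta U})\dif\xi .
\]
Combine this with \eqref{st1} and \eqref{st2}. Let $K\to\infty$, then $\delta\to0$, and then $\Lambda\to\infty$. We conclude that $I^\ep\to\int\mathsf Q(\widehat{\vartheta U})\dif\xi=\int_0^\infty\Q_\varphi(U)\dif t$.
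\end{proof}

\section{Energy estimates for the error system and proof of Theorem \ref{th2}}\label{S4}

In this section the constants $C$ depend only on $U^0$, $t_0$ and the species, and not on $\lambda\in(0,1]$. Let $U$ be a weak solution with dielectric constant $\lambda$. A tilde marks the difference between a quantity attached to $U$ and the same quantity attached to $U^0$. The error system is
\begin{align}
&\p_t\tilde g+v_3\p_3\tilde h+\{\ga\chi,\tilde h\}+u\cdot\np g+v_3\beta\cdot\np h
=-\{\ga{\tilde\chi},h^0\}+Nv_3\tilde E_\parallel,\label{e1}\\
&(\kappa-\lambda\Delta_\perp)\tilde\phi=\rho[\tilde h]+(\lambda-\lambda_0)\Delta_\perp\phi^0,\qquad-\Delta_\perp\tilde A=j[\tilde h].\label{e2}
\end{align}
A weak solution is too rough for \eqref{e1} to be tested with $T\tilde h/M$. We work instead with
\[
\Gamma(t)=\tfrac12\|U_\ini\|_\lambda^2-(U(t),U^0(t))_\lambda+\tfrac12\|U^0(t)\|_\lambda^2 .
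\]

\begin{prop}\label{Pd}
Let $U$ be a weak solution issued from a state $U_\ini$ with $\lambda\np\cdot E_\ini=\rho[f_\ini]$. Assume that $\|U(t)\|_\lambda\le\|U_\ini\|_\lambda$ almost everywhere. Then, for almost every $t\le t_0$,
\[
\tfrac12\|\tilde U(t)\|_\lambda^2\le\Gamma(t)\le C\big(\|U_\ini-U^0(0)\|_\lambda^2+|\lambda-\lambda_0|^2\big).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{th2}]
Choose a sequence $\ep\to0$ that realizes the upper limit in \eqref{rate} and along which $U^\ep$ has a weak-$*$ limit $U$. By Theorem \ref{th1} and Gauss's law at $t=0$, Proposition \ref{Pd} applies to $U$.

The function $\varphi^0=Th^0/M$ is invariant, and it satisfies \eqref{adm} because $j_3[\bar h^0]=0$. It is a limit of elements of $\mathcal T$ in the norm
\begin{equation}\label{dens}
\Big\|\,w\sqrt M\,\|\varphi(\cdot,v)\|_{C^1([0,t_0]\times\T^3)}\Big\|_{L^2_v}.
\end{equation}
To see this, regard $\varphi^0$ as a function of $(t,X,|v_\perp|,v_3)$ and approximate it by finite sums of tensor products. Then restore \eqref{adm} by subtracting multiples of one fixed function of $v$.

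For $\varphi\in\mathcal T$, the identity \eqref{exact} shows that the functions $t\mapsto\sum\iint g[U^\ep]\varphi$ are Lipschitz uniformly in $\ep$. They therefore converge uniformly. By \eqref{unif} and the approximation just described, $(g[W^\ep],h^0)_M$ converges uniformly on $[0,t_0]$.

By \eqref{dual} and \eqref{s2}, this quantity differs from $(W^\ep,U^0)_\lambda$ by
\[
\ep\big(\lambda\p_3E_3^\ep-\rho[(q^\ep)^2],\phi^0\big),
\]
which tends to zero uniformly. Thus $(W^\ep,U^0)_\lambda$ converges uniformly to a continuous representative of $(U,U^0)_\lambda$. Taking $V=U^0(t)$ in \eqref{mod}, we obtain
\[
\limsup_{\ep\to0}\sup_{t\le t_0}\|W^\ep(t)-U^0(t)\|_\lambda^2\le4\operatorname*{ess\,sup}_{t\le t_0}\Gamma(t).
\]
Since $\ep w^2(q^\ep)^2\to0$ in $L^1$ uniformly in time, \eqref{rate} follows from Proposition \ref{Pd}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pd}]
The first inequality is the assumed energy bound. To prove the second, note that all terms of \eqref{weak} are continuous in the norm \eqref{dens}. We may therefore use $\varphi^0$, times a cutoff in time, as a test function. By \eqref{dual}, $(U,U^0)_\lambda=(g,h^0)_M$. This function has an absolutely continuous representative with initial value $(U_\ini,U^0(0))_\lambda$, and
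\begin{multline*}
\frac{\rm d}{{\rm d}t}(U,U^0)_\lambda=(g,\p_th^0+u\cdot\np h^0)_M\\
+\big(h,\,v_3\p_3h^0+v_3\beta\cdot\np h^0+\{\ga\chi,h^0\}\big)_M .
\end{multline*}
Apply \eqref{dual} to the pair $(U,\p_tU^0)$ with constant $\lambda$, and to the pair $(\p_tU^0,U)$ with constant $\lambda_0$. This gives
\[
(g,\p_th^0)_M=(h,\p_tg^0)_M+(\lambda-\lambda_0)(E,\p_tE^0).
\]
Now insert the equation \eqref{g1} for $g^0$. The term containing $E^0_\parallel$ drops out, because $j_3[\bar h]=0$.

We also have
\[
(h^0,\{\ga{\tilde\chi},h^0\})_M=(h^0,v_3\beta\cdot\np h^0)_M=(g^0,u\cdot\np h^0)_M=0 .
\]
Indeed, the first two integrands are transverse divergences, and by \eqref{dual} the third quantity equals $(U^0,u\cdot\np U^0)_{\lambda_0}$. Moreover $\|U^0\|_{\lambda_0}$ is constant, since $(\p_tg^0,h^0)_M=0$. Altogether,
\begin{align}
\Gamma'={}&-(\tilde h,\{\ga{\tilde\chi},h^0\})_M-(\tilde g,u\cdot\np h^0)_M-(\tilde h,v_3\beta\cdot\np h^0)_M\notag\\
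&-(\lambda-\lambda_0)(\tilde E,\p_tE^0).\label{Gam}
\end{align}

The state $\tilde U$ has the form \eqref{form}, so Lemma \ref{Lb} applies to it. By \eqref{e2} and \eqref{gain},
\[
\|\np\ga{\tilde\chi}(\cdot,v)\|\le C\varsigma\big(\|\tilde U\|_0+|\lambda-\lambda_0|\big).
\]
Since $|\np h^0|\le C\exp(C|v|)M$, the first term of \eqref{Gam} is at most $C\|\tilde U\|_0(\|\tilde U\|_0+|\lambda-\lambda_0|)$. The next two are at most $C\|\tilde U\|_0^2$ by \eqref{pol}.

The last term comes from the displacement current. Although the energy controls only $\sqrt\lambda\,\tilde E$, the polarization estimate \eqref{pol} gives
\[
|(\tilde E,\p_tE^0)|=|(\tilde\phi,\Delta_\perp\p_t\phi^0)|\le C\|\tilde U\|_0 .
\]
Hence $\Gamma'\le C\Gamma+C|\lambda-\lambda_0|^2$. Since $\Gamma(0)=\frac12\|U_\ini-U^0(0)\|_\lambda^2$, Gronwall's inequality finishes the proof.
\end{proof}

\end{document}
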